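# Weak automatability of resolution and feasible interpolation for Res(2) are lattice-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open for over twenty years whether resolution is weakly automatable, or equivalently whether 2-DNF resolution, Res(2), has feasible interpolation. We answer both questions negatively under standard subexponential lattice assumptions.

We reduce $n$-dimensional Learning with Errors (LWE), in time $2^{O(\sqrt n\log n)}$, to distinguishing satisfiable 3-CNFs from 3-CNFs with resolution refutations of logarithmic depth. We also give a deterministic worst-case reduction, in time $2^{O(n^{2/3}\log n)}$, from approximating the closest vector problem within $O(n^{3/2})$.

Unless both lattice problems can be solved this fast, no proof system that simulates even tree-like resolution is automatable. If LWE needs exponential time, the $N^{O(\log N)}$ proof search algorithm of Beame and Pitassi is optimal up to a factor $(\log\log N)^2$ in the exponent, whatever proof system the output may use.

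## 1. Introduction

### 1.1 The question

Feasible interpolation turns a short refutation of $A(p,q)\wedge B(p,r)$ into a small circuit that, given $p$, names an unsatisfiable half. It holds for resolution [Kra97] and cutting planes [Pud97]. Beyersdorff, Chew, Mahajan and Shukla [BCMS17] extended it to the resolution calculi for quantified Boolean formulas (QBFs), and showed that it is a special case of strategy extraction.

The basic question about this method is how far it reaches. The first step beyond resolution is Res(2), whose lines are disjunctions of conjunctions of at most two literals. Already this case was open.

The question has an algorithmic form. A refutation system is *automatable in time $T$* if an algorithm finds a refutation of each unsatisfiable $F$ in time $T(N)$, where $N$ is $|F|$ plus the size of a shortest refutation. It is *automatable* if $T$ is polynomial. It is *weakly automatable* if some system that polynomially simulates it is automatable. Equivalently, satisfiable formulas can be efficiently distinguished from formulas with short refutations [Pud03].

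Atserias and Bonet [AB04] proved that resolution is weakly automatable if and only if Res(2) has polynomial-time feasible interpolation.

### 1.2 Previous results

**Strong systems.** Feasible interpolation and weak automatability fail under cryptographic assumptions for:

- Extended Frege, by Krajíček and Pudlák [KP98];
- $\mathrm{TC}^0$-Frege, by Bonet, Pitassi and Raz [BPR00];
- Frege systems of sufficiently large constant depth, by Bonet et al. [BDGMP04], assuming subexponential hardness.

Arteche, Carenini and Gray [ACG24] proved analogous results from LWE. Recently, Del Pia [DP26] proved lattice hardness of satisfiability for formulas whose polytope has Chvátal rank at most one. This rules out weak automatability of cutting planes under polynomial hardness assumptions. None of these results reaches resolution or Res(2).

**Resolution.** Alekhnovich and Razborov [AR08] showed that resolution and tree-like resolution are not automatable, under a parameterized complexity assumption. Atserias and Müller [AM20] showed that automating resolution is NP-hard. Tree-like resolution is automatable in time $N^{O(\log N)}$ [BP96], and de Rezende [dR21] showed that time $N^{o(\log N)}$ would give a subexponential algorithm for 3-SAT.

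These hardness proofs distinguish short from long refutations of unsatisfiable formulas. They do not exclude an algorithm that outputs proofs in a stronger system. The main evidence against weak automatability of resolution was a reduction from parity games [BPT14]. To my knowledge, no hardness result was known under a standard cryptographic assumption. See [ARKR26] for a recent overview of automatability.

### 1.3 New results

Logarithms are binary. A 3-CNF has at most three literals per clause.

A *refutation tree* for $F$ is a decision tree that queries variables and labels each leaf with a clause of $F$ falsified by the answers on its path. A refutation tree of depth $h$ gives a tree-like resolution refutation of width at most $h$ with fewer than $2^{h+1}$ clauses. We study the following promise problem.

> **SHALLOW.** The input is $1^N$ and a 3-CNF $F$ of size at most $N$, with variables among $x_1,\dots,x_N$. Decide whether $F$ is satisfiable or has a refutation tree of depth at most $\log N$.

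Exhaustive search solves SHALLOW in time $N^{O(\log N)}$. The next three theorems are unconditional.

**Theorem 1 (reduction from LWE).** Let $6\le q\le n^{O(1)}$ and $m=\lfloor n\log q\rfloor+1$. Let $k$ be a power of two with $2\le k\le n$. A deterministic algorithm, running in time $2^{O((n\log n)/k)}$, maps $(A,b)\in\mathbb Z_q^{m\times n}\times\mathbb Z_q^m$ to a 3-CNF $F$ with the following properties.

1. If $b\equiv As+e \pmod q$ for some integer vectors $s,e$ with $\|e\|_\infty\le q/(12m)$, then $F$ is satisfiable.
2. For every $A$ and at least half of all $b$, the formula $F$ has a refutation tree of depth $O(k\log k)$.

Taking $k=\Theta(\sqrt n)$ gives a reduction to SHALLOW with $N=2^{\Theta(\sqrt n\log n)}$.

In $\mathrm{GapCVP}_\gamma$, the input is a rational basis of a full-rank lattice $L\subset\mathbb R^n$ and a rational vector $t$, of total bit length $\ell$. The task is to distinguish the *close* case $\operatorname{dist}(t,L)\le1$ from the *far* case $\operatorname{dist}(t,L)>\gamma$.

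**Theorem 2 (worst-case reduction).** For $\gamma=20n^{3/2}$, there is a deterministic many-one reduction from $\mathrm{GapCVP}_\gamma$ to SHALLOW with $N=2^{O(n^{2/3}\log n)}$. It runs in time $2^{O(n^{2/3}\log n)}\operatorname{poly}(\ell)$.

**Theorem 3 (interpolation).** There are explicit CNFs $\mathrm{Tree}_N(p,r,s)\wedge\mathrm{Sat}_N(p,x)$ with Res(2) refutations of size $N^{O(1)}$, such that every interpolant solves SHALLOW for parameter $N$.

Theorems 1 and 2 are the new reductions. Theorem 3 is a variant of the reflection argument of [AB04], which we prove for completeness.

To state the consequences, fix a polynomially bounded modulus $q$. Fix an error distribution $\chi$ on $\mathbb Z$ with $\Pr_{e\sim\chi}[|e|>q/(12m)]=o(1/m)$. An example is $q=n^2$ with a discrete Gaussian of width $\Theta(\sqrt n)$.

An *LWE distinguisher* tells $(A,As+e)$ from a uniform pair, with advantage at least $1/3$ for all large $n$. Here $A$ and $s$ are uniform and $e\sim\chi^m$.

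> **LWE($\beta$).** There is no randomized LWE distinguisher running in time $2^{O(n^\beta)}$.

For the example parameters, this follows from the corresponding quantum worst-case hardness of approximating lattice problems within polynomial factors. See [Reg09], and [Var26, §2.1] for the assumption and its earlier uses.

**Theorem 4 (main theorem).** Let $\mathcal P$ be any refutation system that polynomially simulates tree-like resolution.

**(a)** Assume at least one of the following:

- LWE($\beta$) holds for some $\beta>1/2$;
- $\mathrm{GapCVP}_{20n^{3/2}}$ has no deterministic algorithm running in time $2^{O(n^{2/3}\log n)}\operatorname{poly}(\ell)$.

Then $\mathcal P$ is not automatable. In particular, **neither resolution nor tree-like resolution is weakly automatable.**

**(b)** If either assumption in (a) holds against circuits of the stated size, then **Res(2) does not have feasible interpolation.** Indeed, the formulas of Theorem 3 have no polynomial-size interpolants.

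**(c)** Under LWE($\beta$), the system $\mathcal P$ is not automatable in time $2^{O((\log N)^c)}$ for any $1\le c<2\beta$. If there is no $2^{o(n)}$-time LWE distinguisher, then $\mathcal P$ is not automatable in time
$$N^{o(\log N/(\log\log N)^2)}.$$

Parts (a) and (c) apply at once to resolution, Res($k$), cutting planes and bounded-depth Frege. They apply to Nullstellensatz, polynomial calculus, Sherali–Adams and sum-of-squares, with twin variables and with proofs measured by size. They also apply to every QBF calculus of [BCMS17], since these contain resolution.

Part (b) locates the boundary of feasible interpolation in the Res($k$) hierarchy: it holds for $k=1$ and fails for every $k\ge2$. There is a matching boundary for QBF.

**Corollary 5.** Under the assumption of Theorem 4(b), there are false QBFs with one universal variable that have polynomial-size refutations by universal expansion followed by Res(2). They have no polynomial-size refutations in any system with polynomial-time strategy extraction.

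### 1.4 The idea and its sources

When a system of approximate congruences has no solution, this is often witnessed by a short integer combination of its rows. Such dual witnesses are classical [Hås88, Ban93]. We must turn the witness into a shallow refutation of a formula that is built without knowing the witness.

Split the rows and the columns into $k$ blocks each. The formula has variables for the rounded values of all bounded linear forms on each block. Tables of rounded block inner products are also used by Vardi [Var26] to prove hardness of learning juntas, with the same threshold $\beta>1/2$. Related sparsification reductions appear in [BBTV25]. Paying subexponential size to reach a weaker proof system goes back to [BDGMP04].

Evaluating linear forms from honest tables is not enough here, because a refutation must handle arbitrary assignments. We add consistency constraints that each involve at most four table entries. Any dual witness selects a $k\times k$ grid of these constraints that forms an approximate Tseitin contradiction. Divide and conquer then finds a violated constraint after reading $O(k)$ entries.

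## 2. The grid reduction

For $\theta\in\mathbb R$, let $\|\theta\|_{\mathbb T}$ be its distance to the nearest integer. This is well defined on $\mathbb T=\mathbb R/\mathbb Z$ and satisfies the triangle inequality. In particular, $\|a\theta\|_{\mathbb T}\le|a|\,\|\theta\|_{\mathbb T}$ for integers $a$.

A *congruence system* consists of a matrix $M\in\mathbb Z^{m\times n}$ and, for each row $M_l$:

- a rational *target* $c_l$;
- a rational *tolerance* $\varepsilon_l\ge0$;
- a positive integer *multiplier bound* $h_l$.

The system is *solvable* if some $x\in\mathbb R^n$ satisfies $\|M_lx-c_l\|_{\mathbb T}\le\varepsilon_l$ for all $l$. It is *obstructed* if some $u\in\mathbb Z^m$ satisfies
$$|u_l|\le h_l\ \text{ for all } l,\qquad u^{\mathsf T}M=0,\qquad \|u\cdot c\|_{\mathbb T}\ge\tfrac16,\qquad \sum_l|u_l|\varepsilon_l\le\tfrac1{12}. \tag{1}$$

Let $H\ge2$ be an integer that bounds $m$, $n$, all $h_l$, and the absolute values of the entries of $M$. Put
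$$V=n\log H+\sum_l\log(2h_l+1).$$

**Proposition 6.** Given a congruence system and a power of two $k\ge2$, one can construct a 3-CNF $F$ of size at most $(kH)^{O(1)}2^{O(V/k)}$ such that:

1. if the system is solvable, then $F$ is satisfiable;
2. if the system is obstructed, then $F$ has a refutation tree of depth $O(k\log k)$.

The construction is deterministic, and its running time is polynomial in this size bound and the input length.

### Construction

Partition the columns into blocks $J_1,\dots,J_k$ of size at most $\lceil n/k\rceil$.

Give row $l$ the weight $\log(2h_l+1)$. Partition the rows into blocks $I_1,\dots,I_k$ by adding each row in turn to a currently lightest block. Every row block then has weight at most $V/k+\log(2H+1)$.

Empty blocks are allowed. Write $M[i,j]$ for the submatrix on $I_i\times J_j$, and define
$$Y_i=\{y\in\mathbb Z^{I_i}:|y_l|\le h_l\text{ for all }l\in I_i\},\qquad Z_j=\{z\in\mathbb Z^{J_j}:\|z\|_\infty\le H^3\}.$$
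Each of these sets has at most $H^{O(1)}2^{O(V/k)}$ elements.

Let $Q=32k^2$, a power of two. A *register* is a group of $\log Q$ Boolean variables. Its $Q$ bit patterns encode the elements $0,\frac1Q,\dots,\frac{Q-1}Q$ of $\mathbb T$. We use two families of registers. Their intended values, for a solution $x$, are as follows.

| Register | Indices | Intended value modulo 1 |
|---|---|---|
| $R(i,y,j)$ | $i\in[k],\ y\in Y_i,\ 0\le j\le k$ | $\sum_{j'=1}^{j}y^{\mathsf T}M[i,j']\,x_{J_{j'}}$ |
| $S(j,z)$ | $j\in[k],\ z\in Z_j$ | $z\cdot x_{J_j}$ |

Impose the following constraints for all $i,j\in[k]$ and all $y\in Y_i$.

**(Z)** $R(i,y,0)=0$ and $S(j,0)=0$.

**(B)** $\displaystyle\Big\|R(i,y,k)-\sum_{l\in I_i}y_lc_l\Big\|_{\mathbb T}\le\sum_{l\in I_i}|y_l|\varepsilon_l+\frac1Q.$

**(C)** For all $z,z'\in Z_j$ with $z'=z+M[i,j]^{\mathsf T}y$,
$$\big\|R(i,y,j)-R(i,y,j-1)-S(j,z')+S(j,z)\big\|_{\mathbb T}\le\frac2Q .$$

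Each constraint involves at most four registers. Encode it by one clause for each violating assignment to those registers. This gives at most $Q^4$ clauses, each of width at most $4\log Q$.

Finally, replace each clause $\ell_1\vee\dots\vee\ell_w$ with $w>3$ by
$$(\ell_1\vee\ell_2\vee a_1),\quad(\neg a_1\vee\ell_3\vee a_2),\quad\dots,\quad(\neg a_{w-3}\vee\ell_{w-1}\vee\ell_w),$$
using fresh auxiliary variables. The result is $F$.

There are $O(k^2\max_i|Y_i|\max_j|Z_j|)$ constraints, so the size and time bounds follow.

### Proof of part 1

Let $x$ be a solution. Give each register its intended value, rounded to a nearest multiple of $1/Q$. Each rounding error is at most $1/(2Q)$.

The constraints (Z) hold exactly.

The intended value of $R(i,y,k)$ is $\sum_{l\in I_i}y_lM_lx$. Since the $y_l$ are integers, its distance in $\mathbb T$ from $\sum_{l\in I_i}y_lc_l$ is at most $\sum_{l\in I_i}|y_l|\varepsilon_l$. So (B) holds.

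In (C), the intended values of $R(i,y,j)-R(i,y,j-1)$ and of $S(j,z')-S(j,z)$ both equal $y^{\mathsf T}M[i,j]\,x_{J_j}$. They cancel, and the four rounding errors total at most $2/Q$.

Thus all constraints hold, and the assignment extends to the auxiliary variables.

### Proof of part 2

Fix $u$ satisfying (1). We describe a query procedure that finds a false clause under every assignment. The procedure depends on $u$, while $F$ does not.

Put
$$y_i=u_{I_i},\qquad z_{i,j}=\sum_{i'=1}^{i}M[i',j]^{\mathsf T}y_{i'}\quad(0\le i\le k).$$
Then $y_i\in Y_i$. Also $z_{i,j}\in Z_j$, because its entries are at most $mH^2\le H^3$ in absolute value. We have $z_{0,j}=0$ by definition, and $z_{k,j}=0$ because $u^{\mathsf T}M=0$.

For the assignment being queried, let $R_{i,j}$ be the value of $R(i,y_i,j)$, and let $S_{i,j}$ be the value of $S(j,z_{i,j})$. Some of these registers may coincide; the procedure never repeats a query.

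Define the *defect* of a cell $(i,j)\in[k]^2$ by
$$\delta_{i,j}=R_{i,j}-R_{i,j-1}-S_{i,j}+S_{i-1,j}\in\mathbb T .$$
The inequality $\|\delta_{i,j}\|_{\mathbb T}\le2/Q$ is one of the constraints (C).

For a square $X=\{a+1,\dots,a+t\}\times\{b+1,\dots,b+t\}$, let $\Delta(X)$ be the sum of the defects of its cells. This sum telescopes:
$$\Delta(X)=\sum_{i=a+1}^{a+t}\big(R_{i,b+t}-R_{i,b}\big)-\sum_{j=b+1}^{b+t}\big(S_{a+t,j}-S_{a,j}\big). \tag{2}$$
So $\Delta(X)$ is determined by the at most $4t$ *boundary registers* appearing in (2). Call $X$ *heavy* if $\|\Delta(X)\|_{\mathbb T}>2t^2/Q$.

**Start.** Read the boundary registers of the full square $[k]^2$. If one of them violates (Z) or (B), we have found a violated constraint.

Otherwise $R_{i,0}=S_{0,j}=S_{k,j}=0$ for all $i,j$, so $\Delta([k]^2)=\sum_iR_{i,k}$. By (B) and (1),
$$\|\Delta([k]^2)\|_{\mathbb T}\ \ge\ \|u\cdot c\|_{\mathbb T}-\sum_l|u_l|\varepsilon_l-\frac kQ\ \ge\ \frac1{12}-\frac1{64}\ >\ \frac1{16}=\frac{2k^2}Q .$$
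Hence the full square is heavy.

**Step.** Suppose we have read the boundary of a heavy square of side $t\ge2$. Read the at most $2t$ registers on its two midlines. We then know the boundaries of its four quadrants, and hence their values of $\Delta$.

These four values sum to the value for the whole square. Since $4\cdot2(t/2)^2/Q=2t^2/Q$, the triangle inequality shows that some quadrant is heavy. Continue with that quadrant.

**End.** A heavy square of side 1 is a violated constraint (C), and all its registers have been read.

In total we read at most $4k+2k+k+\dots<8k$ registers. The answers falsify one of the clauses that encode the violated constraint. If this clause was split, query its auxiliary variables; one of its pieces must be false.

The depth is at most $(8k+4)\log Q=O(k\log k)$. ∎

## 3. Proof of Theorem 1

Represent the entries of $A$ and $b$ in $\{0,\dots,q-1\}$. Form a congruence system with matrix
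$$M=\begin{pmatrix}A\\ qI_n\end{pmatrix}.$$

- Row $l$ of $A$ has target $b_l/q$, tolerance $1/(12m)$ and multiplier bound $1$.
- Each row of $qI_n$ has target $0$, tolerance $0$ and multiplier bound $m$.

We may take $H=qm$, and then $V=O(n\log n)$. Since $k\le n$, Proposition 6 runs in time $2^{O((n\log n)/k)}$.

If $b\equiv As+e$ with $\|e\|_\infty\le q/(12m)$, then $x=s/q$ solves the system. This proves part 1.

For part 2, fix $A$. Since $2^m>q^n$, two distinct vectors in $\{0,1\}^m$ have the same product with $A$ modulo $q$. Their difference is a nonzero $v\in\{-1,0,1\}^m$ with $A^{\mathsf T}v\equiv0\pmod q$. Put
$$u=(v,\,-A^{\mathsf T}v/q).$$
This integer vector respects the multiplier bounds. It satisfies $u^{\mathsf T}M=0$ and $\sum_l|u_l|\varepsilon_l\le1/12$.

It remains to consider $u\cdot c=(v\cdot b)/q$. The vector $v$ depends only on $A$ and has an entry $\pm1$. So $v\cdot b$ is uniform modulo $q$ when $b$ is uniform. At most $q/3+1\le q/2$ residues $a$ have $\|a/q\|_{\mathbb T}<1/6$. Thus the system is obstructed for at least half of all $b$. ∎

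## 4. Proof of Theorem 2

An arbitrary lattice basis may need so much precision that Proposition 6 gives no saving. We first spend subexponential time to bring the precision down to $O(n^{1/3}\log n)$ bits per entry.

We assume $n$ is large, since instances of bounded dimension can be solved in polynomial time. Write $|v|$ for the Euclidean norm, $L^*$ for the dual lattice, and $\lambda_1$ for the length of a shortest nonzero lattice vector.

### 4.1 Tools

Besides Minkowski's theorem and Poisson summation, we use two published results.

**Block reduction** ([Sch87, GN08], with the exact solver of [MV13]). Let $2\le\kappa\le n$. Given a rational lattice of rank at most $n$, one can deterministically find a nonzero vector of length at most $\alpha\lambda_1$, where $\alpha=\kappa^{O(n/\kappa)}$. The running time is $2^{O(\kappa)}$ times a polynomial in the input length.

**Gaussian tails** ([Ban93, Lemma 1.5]). Put $\rho(X)=\sum_{v\in X}e^{-\pi|v|^2}$. For every full-rank lattice $\Lambda\subset\mathbb R^n$ and every $t\in\mathbb R^n$,
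$$\rho\big(\{v\in\Lambda-t:|v|>\sqrt n\}\big)\le2^{-n}\rho(\Lambda).$$

The following three lemmas are standard in substance. We prove the forms we need.

**Lemma 7.** Let $n\ge3$ and $1\le d\le n$. Let $\Lambda\subset\mathbb R^d$ be a full-rank lattice with $\operatorname{dist}(t,\Lambda)>\Gamma>0$. Then some $w\in\Lambda^*$ has $|w|\le n/\Gamma$ and $\|w\cdot t\|_{\mathbb T}\ge1/6$.

*Proof.* We may assume $d=n$. Otherwise use $\Lambda\oplus\mathbb Z^{n-d}$ and $(t,0)$, and keep the first $d$ coordinates of the resulting $w$. By scaling, we may also assume $\Gamma=\sqrt n$.

Draw $w\in\Lambda^*$ with probability proportional to $e^{-\pi|w|^2}$. Poisson summation and the tail bound give
$$\mathbb E\cos(2\pi\,w\cdot t)=\frac{\rho(\Lambda-t)}{\rho(\Lambda)}\le\frac18,\qquad \Pr\big[|w|>\sqrt n\big]\le\frac18 .$$
If every $w$ with $|w|\le\sqrt n$ had $\|w\cdot t\|_{\mathbb T}<1/6$, the expectation would be at least $\frac78\cdot\frac12-\frac18>\frac18$. This is a contradiction. ∎

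**Lemma 8.** In time $2^{O(\kappa)}\operatorname{poly}(\ell)$, one can compute a basis $d_1,\dots,d_n$ of $L^*$ whose Gram–Schmidt lengths satisfy
$$g_i\le Wg_j\quad\text{for all }i\le j,\qquad\text{where }W=(\alpha\sqrt n)^{2+\ln n}.$$

*Proof.* Suppose $d_1,\dots,d_{i-1}$ have been chosen, and let $\pi_i$ be the projection orthogonal to them. Apply block reduction to $\pi_i(L^*)$, and divide the resulting vector by an integer to make it primitive. Lift it to $d_i\in L^*$, and size-reduce $d_i$ against the earlier vectors. This produces a basis with $g_i\le\alpha\lambda_1(\pi_i(L^*))$.

Each $g_i$ is at most $\alpha$ times the largest length in the initial basis of $L^*$, and $|d_i|^2\le\sum_{j\le i}g_j^2$. So all bit lengths stay polynomial.

Fix $j$. For $i\le j$, let $a_i$ be the average of $\ln g_i,\dots,\ln g_j$, and put $\eta=\ln(\alpha\sqrt n)$. Minkowski's theorem, applied to the lattice generated by $\pi_i(d_i),\dots,\pi_i(d_j)$, gives
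$$\ln g_i\le\eta+a_i.$$
For $i<j$ we have $(j-i+1)a_i=\ln g_i+(j-i)a_{i+1}$, and hence $a_i\le a_{i+1}+\eta/(j-i)$.

Since $a_j=\ln g_j$, summing gives $a_i\le\ln g_j+\eta(1+\ln n)$. Therefore $\ln g_i\le\ln g_j+\eta(2+\ln n)$. ∎

**Lemma 9** (Seysen [Sey93]). Let $U$ be a rational unit lower triangular matrix of order at most $n$. In polynomial time one can find an integer unit lower triangular matrix $T$ such that all entries of $TU$ and $(TU)^{-1}$ are at most $n^{\lceil\log n\rceil}$ in absolute value.

*Proof.* Split the matrix into two diagonal blocks of nearly equal order, and reduce them recursively to $U_1$ and $U_2$. Let $X$ be the resulting lower left block.

Integer row operations can replace $X$ by $X+YU_1$ for any integer matrix $Y$. Choose $Y$ so that $E=XU_1^{-1}+Y$ has entries in $[-\frac12,\frac12]$. The matrix and its inverse are now
$$\begin{pmatrix}U_1&0\\EU_1&U_2\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}U_1^{-1}&0\\-U_2^{-1}E&U_2^{-1}\end{pmatrix}.$$
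The bound on the entries grows by a factor of at most $n$ at each of the at most $\lceil\log n\rceil$ levels.

Integer row operations preserve a common denominator of $U$. So the reduced matrices, and the transformations $T=(TU)U^{-1}$, have polynomial bit length at every level. ∎

### 4.2 The reduction

Whenever the reduction determines the answer itself, it outputs a fixed SHALLOW instance of the appropriate kind.

Take $\kappa=\lceil n^{2/3}\log n\rceil$ and apply Lemma 8. Then
$$\log W=O\big((n/\kappa)\log^2n\big)=O(n^{1/3}\log n).$$

Use the orthonormal coordinates given by the Gram–Schmidt vectors. The matrix with rows $d_i$ is then $D=UG$, where $U$ is rational and unit lower triangular, and $G=\operatorname{diag}(g_1,\dots,g_n)$. The numbers $g_i^2$ and $c_i=d_i\cdot t$ are rational.

A vector $e$ satisfies $t-e\in L$ exactly when
$$De\equiv c\pmod{\mathbb Z^n}. \tag{3}$$
In the close case, (3) has a solution of norm at most 1. In the far case, all its solutions have norm greater than $\gamma$.

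**Step 1: remove the small $g_i$.** Let $p\ge0$ be maximal such that $g_1,\dots,g_p\le1/3$. Define rationals $\theta_1,\dots,\theta_p\in[-\frac12,\frac12)$ successively by
$$\theta_i\equiv c_i-\sum_{j<i}U_{ij}\theta_j\pmod1 .$$
A solution of (3) with $|e|\le1$ has $|g_ie_i|\le1/3$ for $i\le p$. By induction, it has $g_ie_i=\theta_i$ for these $i$.

If $\sum_{i\le p}\theta_i^2/g_i^2>1$, answer "far". Otherwise, if $p=n$, answer "close".

In the remaining case, substitute $e_i=\theta_i/g_i$ for $i\le p$. This leaves congruences $D'e'\equiv c'$, where $D'$ is the block of $D$ on the indices greater than $p$, and
$$c'_i=c_i-\sum_{j\le p}U_{ij}\theta_j.$$
In the close case, they have a solution of norm at most 1. In the far case, all their solutions have norm greater than $\gamma-1$.

Since $g_{p+1}>1/3$, Lemma 8 gives $g_j>1/(3W)$ for all $j>p$.

**Step 2: remove the large $g_i$.** In the far case, apply Lemma 7 to the lattice $(D')^{-1}\mathbb Z^{n-p}$ and the target $(D')^{-1}c'$. We obtain an integer vector $u$ such that $w=(D')^{\mathsf T}u$ satisfies
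$$\|w\|_1\le\frac{n^{3/2}}{\gamma-1}\le\frac1{19},\qquad\text{and}\qquad\|u\cdot c'\|_{\mathbb T}\ge\frac16 . \tag{4}$$
If $j$ is the last index with $u_j\ne0$, then $w_j=u_jg_j$. Hence $g_j\le1$.

So if no index $j>p$ has $g_j\le1$, answer "close". Otherwise let $r$ be the last such index, and delete all rows and columns after $r$.

By triangularity, a short solution in the close case restricts to a short solution of the smaller system. In the far case, both $u$ and $w$ vanish after index $r$, so (4) still holds. By Lemma 8, all remaining $g_j$ lie in $[1/(3W),W]$.

**Step 3: bound the matrix and its inverse.** Write the remaining matrix as $U_0G_0$, and the remaining right-hand side as $c^0$. Apply Lemma 9 to $U_0$, and put
$$B=TU_0G_0,\qquad \hat c=Tc^0 .$$
Choose an integer $K\ge3Wn^{\lceil\log n\rceil}$ with $\log K=O(n^{1/3}\log n)$. It bounds the absolute values of all entries of $B$ and $B^{-1}$.

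Since $T$ is unimodular, the two cases now read as follows.

- **Close:** some $e$ with $|e|\le1$ satisfies $Be\equiv\hat c$ modulo 1.
- **Far:** the integer vector $v=T^{-\mathsf T}u$ satisfies $\|B^{\mathsf T}v\|_1\le1/19$ and $\|v\cdot\hat c\|_{\mathbb T}\ge1/6$.

In the far case we also have $\|v\|_\infty\le K\|B^{\mathsf T}v\|_1\le K$.

**Step 4: round.** Let $P=100n^2K$. Compute an integer matrix $A$ that is entrywise within 1 of $PB$. This only requires approximating square roots of rationals. Form a congruence system with matrix
$$M=\begin{pmatrix}A\\ I\end{pmatrix}.$$
The rows of $A$ have targets $\hat c$ and tolerance $n/P$. The rows of $I$ have target $0$ and tolerance $1/P$. All multiplier bounds are $P$.

In the close case, $x=e/P$ is a solution. Indeed, $|x_j|\le1/P$ and
$$|A_ix-B_ie|\le\|e\|_1/P\le n/P.$$

In the far case, consider the multiplier vector $(v,-A^{\mathsf T}v)$. It annihilates $M$, and its inner product with the targets is $v\cdot\hat c$. Moreover,
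$$\|A^{\mathsf T}v\|_1\le P\|B^{\mathsf T}v\|_1+n^2K\le P\Big(\frac1{19}+\frac1{100}\Big).$$
So it respects the multiplier bounds. Its weighted sum of tolerances is at most
$$\frac{n^2K}P+\frac1{19}+\frac1{100}=\frac1{19}+\frac1{50}<\frac1{12}.$$
Thus the system is obstructed.

Finally, we may take $H=2PK$. Then $\log H=O(n^{1/3}\log n)$ and $V=O(n^{4/3}\log n)$. Apply Proposition 6 with $k=\Theta(n^{2/3})$. Both the logarithm of the formula size and the refutation depth are $O(n^{2/3}\log n)$. A suitable $N=2^{O(n^{2/3}\log n)}$ completes the reduction. ∎

## 5. Proof of Theorem 3

Res(2) has the axioms $\ell\vee\neg\ell$ for literals $\ell$, the weakening rule, and the rules
$$\frac{D\vee\ell_1\qquad D'\vee\ell_2}{D\vee D'\vee(\ell_1\wedge\ell_2)},\qquad\qquad\frac{D\vee\bigwedge_{i\le t}\ell_i\qquad D'\vee\bigvee_{i\le t}\neg\ell_i}{D\vee D'}\quad(t\in\{1,2\}).$$
These are called $\wedge$-introduction and cut. A term $\ell_1\wedge\ell_2$ in a line can be replaced by either literal, by a cut with a weakened axiom.

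An *interpolant* for an unsatisfiable $A(p,q)\wedge B(p,r)$ is a Boolean function $I(p)$ such that $I(p)=0$ implies that $A(p,\cdot)$ is unsatisfiable, and $I(p)=1$ implies that $B(p,\cdot)$ is unsatisfiable.

### The formulas

Let $N\ge2$ and $h=\lfloor\log N\rfloor$. Let $C$ range over all clauses with at most three literals on $x_1,\dots,x_N$. The shared variable $p_C$ says that $C$ belongs to the input formula.

Write $[x_i\ne0]$ for the literal $x_i$, and $[x_i\ne1]$ for $\neg x_i$. Write $\preceq$ for the prefix order on binary strings.

The formula $\mathrm{Sat}_N(p,x)$ consists of the clauses $\neg p_C\vee C$.

The formula $\mathrm{Tree}_N(p,r,s)$ describes a complete refutation tree of depth $h$. For $\sigma\in\{0,1\}^{<h}$, the variable $r_{\sigma,i}$ says that node $\sigma$ queries $x_i$. For $\lambda\in\{0,1\}^h$, the variable $s_{\lambda,C}$ says that leaf $\lambda$ is labelled $C$. The clauses are:

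- **(T1)** $\bigvee_ir_{\sigma,i}$, and $\neg r_{\sigma,i}\vee\neg r_{\sigma,j}$ for $i\ne j$;
- **(T2)** $\bigvee_Cs_{\lambda,C}$, and $\neg s_{\lambda,C}\vee p_C$;
- **(T3)** $\neg s_{\lambda,C}\vee\bigvee_{\sigma:\,\sigma a\preceq\lambda}r_{\sigma,i}$, for each literal $[x_i\ne a]$ of $C$.

Let $p$ encode a 3-CNF $F$. If $F$ is satisfiable, then so is $\mathrm{Sat}_N(p,\cdot)$, and every interpolant outputs 0.

Suppose instead that $F$ has a refutation tree of depth at most $h$. Pad it to a complete tree with arbitrary queries, letting new leaves inherit their labels. This satisfies $\mathrm{Tree}_N(p,\cdot,\cdot)$, so every interpolant outputs 1. Hence every interpolant solves SHALLOW.

### The refutation

Define the 2-DNFs
$$D_{\sigma,a}=\bigvee_i\big(r_{\sigma,i}\wedge[x_i\ne a]\big),\qquad E_\tau=\bigvee_{\sigma a\preceq\tau}D_{\sigma,a}.$$
The line $E_\tau$ says that the assignment $x$ does not reach node $\tau$. We derive these lines from the leaves to the root, where $E_\tau$ is empty.

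**Leaves.** Fix $\lambda$ and $C$, and let $\ell=[x_i\ne a]$ be a literal of $C$. Start from (T3), and apply $\wedge$-introduction with the axiom $\ell\vee\neg\ell$ to each disjunct $r_{\sigma,i}$. After weakening, this gives
$$\neg s_{\lambda,C}\vee\neg\ell\vee E_\lambda .$$
From (T2) and $\mathrm{Sat}_N$ we get $\neg s_{\lambda,C}\vee C$. Cutting away the literals of $C$, and weakening if necessary, gives $\neg s_{\lambda,C}\vee E_\lambda$. Cutting these lines against $\bigvee_Cs_{\lambda,C}$ gives $E_\lambda$.

**Internal nodes.** Suppose we have derived $E_{\sigma a}=E_\sigma\vee D_{\sigma,a}$ for $a=0,1$. Fix $i$. In $D_{\sigma,a}$, replace the $i$-th term by $[x_i\ne a]$, and each other term by its literal $r_{\sigma,j}$. Cutting with the two-literal clauses of (T1) gives
$$E_\sigma\vee\neg r_{\sigma,i}\vee[x_i\ne a]\qquad(a=0,1).$$
A cut on $x_i$ gives $E_\sigma\vee\neg r_{\sigma,i}$. Cutting these lines against $\bigvee_ir_{\sigma,i}$ gives $E_\sigma$.

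There are fewer than $2N$ nodes, and each needs a derivation of size $N^{O(1)}$. ∎

## 6. Proofs of Theorem 4 and Corollary 5

Time bounds are taken to be nondecreasing, time-constructible and at least linear.

**Proof of Theorem 4.** Suppose $\mathcal P$ is automatable in time $T$. Every unsatisfiable instance of SHALLOW has a $\mathcal P$-refutation of size $N^{O(1)}$. Run the automating algorithm for $T(N^{O(1)})$ steps, and check whether it has produced a refutation. By soundness, this never happens for a satisfiable formula. So SHALLOW is solvable in time
$$T'(N)=T(N^{O(1)})^{O(1)},$$
and this time bound also holds outside the promise.

Apply this algorithm to the formula of Theorem 1 with $k=\Theta(\sqrt n)$. On an LWE instance, it answers "satisfiable" with probability $1-o(1)$. On a uniform instance, it does so with probability at most $1/2$. We obtain an LWE distinguisher running in time
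$$T'\big(2^{O(\sqrt n\log n)}\big). \tag{5}$$

*(a)* If $T$ is polynomial, then (5) is $2^{O(\sqrt n\log n)}$. This contradicts LWE($\beta$) for every $\beta>1/2$. Theorem 2 likewise gives a deterministic algorithm for $\mathrm{GapCVP}_{20n^{3/2}}$ in time $2^{O(n^{2/3}\log n)}\operatorname{poly}(\ell)$. So both assumptions fail.

*(b)* By Theorem 3, polynomial-size interpolants give polynomial-size circuits for SHALLOW. Composing them with the two reductions gives circuits of size $2^{O(\sqrt n\log n)}$ for LWE, and of size $2^{O(n^{2/3}\log n)}\operatorname{poly}(\ell)$ for GapCVP.

*(c)* If $\log T(N)=O((\log N)^c)$ with $1\le c<2\beta$, then the logarithm of (5) is
$$O(n^{c/2}\log^cn)=o(n^\beta).$$
If $\log T(N)=o(\log^2N/(\log\log N)^2)$, substitute $\log N=\Theta(\sqrt n\log n)$ and $\log\log N=\Theta(\log n)$. The logarithm of (5) is then $o(n)$. ∎

Both reductions are deterministic. So the same proof excludes randomized or quantum automating algorithms, provided the assumption is made against such algorithms.

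**Proof of Corollary 5.** Following [BCMS17, §5], consider
$$\Phi_N=\exists p\;\forall b\;\exists r,s,x.\ \ (\mathrm{Tree}_N\vee b)\wedge(\mathrm{Sat}_N\vee\neg b),$$
where $b$ or $\neg b$ is added to each clause of the respective part.

Expanding $b$ gives $\mathrm{Tree}_N\wedge\mathrm{Sat}_N$, up to renaming $r,s,x$. By Theorem 3, this has a polynomial-size Res(2) refutation.

A winning strategy for $b$ can choose $b=0$ only when $\mathrm{Tree}_N$ is unsatisfiable at $p$, and $b=1$ only when $\mathrm{Sat}_N$ is. So every winning strategy is an interpolant. By Theorem 4(b), none has polynomial-size circuits. ∎

The general link between interpolation and strategy extraction for expansion systems is due to Chew and Clymo [CC20]. Extended Frege with universal reduction has strategy extraction [BBCP20], and it simulates expansion followed by resolution [CS22]. Under the assumption of Corollary 5, it does not simulate expansion followed by Res(2).

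## 7. Scope of the result

Some assumption is necessary, since P = NP would make every refutation system automatable. NP-hardness of SHALLOW is not to be expected, because both sides of the promise are in NP and the problem has a quasipolynomial algorithm. Our assumptions are subexponential ones. We do not know whether polynomial hardness of LWE suffices.

For tree-like resolution, Theorem 4(c) nearly determines the complexity of weak automatability. If LWE($\beta$) holds for every $\beta<1$, then the exponent 2 in the upper bound $2^{O(\log^2N)}$ is optimal. For general resolution the same lower bound applies, and it remains open whether a quasipolynomial algorithm exists.
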